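\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[all]{xy}
\usepackage[margin=27mm]{geometry}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Oo}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GO}{\mathrm{GO}}
\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Frob}{\mathrm{Frob}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
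\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The Tate conjecture for Hilbert--Siegel sixfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Tate classes in the middle cohomology of the Shimura variety of $\GSp_4$ over a real quadratic field. Fix a stable cuspidal packet without self-twists and a prime $\ell\geq5$. We show that Tate classes occur only if a twisted Asai $L$-function has a pole, and we determine the members of the packet on which the embedded Siegel threefolds have a nonzero class. For these members, which include the generic one, we prove the Tate conjecture over every number field. No ramification hypothesis is imposed. The cycle classes are detected by a theta correspondence with a six-dimensional quadratic space.
\end{abstract}

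\maketitle
\tableofcontents

\section{Introduction}
Let $E$ be a real quadratic field with $\Gal(E/\Q)=\{1,\sigma\}$ and quadratic character $\eta$. Let $H=\GSp_4$ over $\Q$ and $G=\mathrm{Res}_{E/\Q}\GSp_4$. For a neat open compact subgroup $K\subset G(\A_f)$, the Hilbert--Siegel variety $X_K$ is a smooth quasi-projective sixfold over $\Q$. The inclusion $H\subset G$ maps Siegel threefolds to $X_K$. The geometric components of the Hecke translates of their images will be called \emph{Siegel cycles}. Fix a prime $\ell$ and an isomorphism $\Ql\cong\C$. For a number field $k$ with absolute Galois group $\Gamma_k$, the Tate conjecture predicts that
\[H^6(X_{K,\overline\Q},\Ql(3))^{\Gamma_k}\]
is spanned by the classes of algebraic cycles defined over $k$.

With $\GL_2$ in place of $\GSp_4$, the Siegel cycles become the Hirzebruch--Zagier curves. Harder--Langlands--Rapoport \cite{HLR} used them to prove the conjecture for the non-CM part of Hilbert modular surfaces, and the CM part was completed in \cite{Kl,MR}. There are extensions to Hilbert modular varieties of larger dimension \cite{GH,Ra}. For $\GSp_4$, the divisors on Siegel threefolds are treated in \cite{Qiu,Wr}, and Sweeting \cite{Sw} studies endoscopic classes on the product of a Siegel threefold and a modular curve. This paper concerns the stable part of $H^6(X_K)$, where we know of no earlier algebraicity result.

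By a \emph{stable parameter} we mean a pair $(\Pi,\omega)$, consisting of a cuspidal representation $\Pi$ of $\GL_4(\A_E)$ and a Hecke character $\omega$ of $E$ of finite order, such that
\begin{itemize}
\item the partial $L$-function $L^S(s,\Pi,\wedge^2\otimes\omega^{-1})$ has a pole at $s=1$;
\item at both real places, $\omega_v$ is trivial and $\Pi_v$ has parameter $\Ind_{W_\C}^{W_\R}(z/\bar z)^{3/2}\oplus\Ind_{W_\C}^{W_\R}(z/\bar z)^{1/2}$.
\end{itemize}
These parameters account for the cuspidal cohomology which is neither CAP nor endoscopic. We say that $\Pi$ has \emph{no self-twist} if $\Pi\otimes\chi\not\cong\Pi$ for all $\chi\neq1$.

A stable parameter determines a finite packet of representations $\pi_f=\otimes_v\pi_v$ of $G(\A_f)$, exactly one of which is generic. We call $\pi_f$ \emph{balanced} if
\begin{itemize}
\item $\pi_v$ is generic whenever $v$ lies above an inert or ramified prime;
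\item for each split prime $p=ww'$, the representations $\pi_w$ and $\pi_{w'}$ are both generic or both nongeneric.
\end{itemize}
Set
\[U(\pi_f)=\Hom_{G(\A_f)}\Big(\pi_f,\ \varinjlim_K H^6(X_{K,\overline\Q},\Ql(3))\Big).\]
This is a $16$-dimensional representation of $\Gamma_\Q$, and $U(\pi_f)\otimes\pi_f^K$ is a direct summand of $H^6(X_{K,\overline\Q},\Ql(3))$ (Proposition \ref{coh}). Our main result is the following.

\begin{theorem}\label{main}
Let $(\Pi,\omega)$ be a stable parameter such that $\Pi$ has no self-twist, and let $\pi_f$ belong to its packet. Let $\ell\geq5$ and let $k$ be any number field.
\begin{enumerate}[(i)]
\item If $L^S(s,\Pi,\As\otimes\mu^{-1})$ is regular at $s=1$ for every Dirichlet character $\mu$, then $U(\pi_f)^{\Gamma_k}=0$.
\item Otherwise there is a pole for exactly one $\mu$, and $\dim U(\pi_f)^{\Gamma_k}\leq1$. In this case some Siegel cycle has a nonzero $\pi_f$-component if and only if $\pi_f$ is balanced.
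\item In case (ii), assume that $\pi_f$ is balanced. Then
\[\dim U(\pi_f)^{\Gamma_k}=\begin{cases}1,&\text{if }\mu|_{\Gamma_k}=1,\\0,&\text{otherwise.}\end{cases}\]
For every $K$, each element of $U(\pi_f)^{\Gamma_k}\otimes\pi_f^K$ is a $\Ql$-linear combination of classes of $k$-rational sums of Siegel cycles.
\end{enumerate}
\end{theorem}

Thus the Tate conjecture holds for the $\pi_f$-part of $H^6(X_K)$ whenever $\pi_f$ is balanced, and in particular whenever it is generic. For such $\pi_f$ and for $k/\Q$ abelian, we also obtain Tate's formula for the order of the pole, in its automorphic form:
\begin{equation}\label{pole}
\dim U(\pi_f)^{\Gamma_k}=-\mathrm{ord}_{s=1}\prod_{\chi\in\widehat{\Gal(k/\Q)}}L^S(s,\Pi,\As\otimes\chi).
\end{equation}
At full level, for fields of prime discriminant, the hypotheses on $\Pi$ and $\pi_f$ are automatic.

\begin{corollary}\label{levelone}
Assume that $E$ has odd narrow class number and that $\ell\geq5$. Then the Tate conjecture holds over every number field for the whole stable part of $H^6(X_{G(\Zh)})$.
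\end{corollary}

The cycle classes are governed by a Galois period. Let $\lambda$ denote the similitude character. For a cusp form $f$ on $G(\A)$ with central character $\omega$ and a Dirichlet character $\mu$ with $\mu^2=\omega|_{\A^\times}$, set
\[\mathcal P_\mu(f)=\int_{\A^\times H(\Q)\backslash H(\A)}f(h)\,\mu^{-1}(\lambda(h))\,dh.\]
Let $\pi^g$ and $\pi^h$ be the generic and the holomorphic discrete series of $\GSp_4(\R)$ which are cohomological for the trivial coefficient system.

\begin{theorem}\label{period}
Let $(\Pi,\omega)$ be a stable parameter and let $\pi_f$ be a balanced member of its packet. Set $\pi_0=\pi^g$ or $\pi^h$ according as the number of primes above which $\pi_f$ is nongeneric is even or odd. If $\mu^2=\omega|_{\A^\times}$ and $L^S(s,\Pi,\As\otimes\mu^{-1})$ has a pole at $s=1$, then $\mathcal P_\mu$ is nonzero on $\pi_f\otimes\pi_0\otimes\pi_0$.
\end{theorem}

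We outline the two halves of the argument. For the lower bound, we lift $\pi$ to the similitude group of a six-dimensional quadratic space, which is essentially an inner form of $\GL_4$. A see-saw identity and the second term identity of Gan--Qiu--Takeda \cite{GQT} express the Galois period of the lift as a value of a zeta integral, and this integral unfolds to $\mathcal P_\mu$. The see-saw pair and the orbit decomposition are those used by Lu \cite[\S4]{Lu2} for the $p$-adic distinction problem. He applied a global see-saw of this type to $\GL_2$ in \cite{Lu1}.

For the upper bound, we do not compute $U(\pi_f)$. We combine the Eichler--Shimura relation with Hodge--Tate weights, a method which goes back to Taylor \cite{Ta} (see also \cite{Ne}). In our case the Sen operator belongs to an $\mathfrak{sl}_2$ inside the monodromy algebra, so the number of Tate classes is at most $h^{3,3}-h^{4,2}=1$.

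\begin{remark}
Lu's thesis \cite{Lu3} is also devoted to $\GSp_4$-periods. We have not been able to consult it, and we claim no priority for the globally generic case of Theorem \ref{period}.
\end{remark}

\begin{remark}
We use the multiplicity formula of Gee--Ta\"ibi \cite{GeT}. It rests on Arthur's classification, whose outstanding inputs are the subject of the preprints \cite{AGIKMS,HD}. We quote the congruence relation from \cite{Lee}. The preprint \cite{MOY} is needed only when $\pi_f$ is nongeneric.
\end{remark}

Section \ref{s:coh} describes the stable cohomology of $X_K$. Theorem \ref{period} is proved in \S\ref{s:period}. In \S\ref{s:tate} we bound the space of Tate classes, and in \S\ref{s:proof} we compute the cycle classes and prove Theorem \ref{main}.

\section{The cohomology of Hilbert--Siegel sixfolds}\label{s:coh}
\subsection{Notation}
\begin{itemize}
\item $\A$ and $\A_E$ are the adele rings of $\Q$ and $E$, and $N$ is the norm from $E$ to $\Q$.
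\item $\Frob$ is a geometric Frobenius element and $\varepsilon$ is the cyclotomic character. Hecke characters of finite order are regarded as Galois characters by sending uniformizers to $\Frob$.
\item $(\Pi,\omega)$ is a stable parameter. For an unramified split prime $p=ww'$, the Satake parameters of $\Pi_w$ and $\Pi_{w'}$ are $\{\alpha_i\}$ and $\{\beta_j\}$.
\item $K_0=\R_{>0}\mathrm U(2)\subset\GSp_4(\R)$, and $\mathfrak p$ is the complexified tangent space of the Siegel half-space.
\end{itemize}

\subsection{The packets}\label{packets}
By \cite[Theorem 3.5]{Mok}, every $\Pi_v$ is tempered and there is a semisimple representation
\[\rho:\Gamma_E\longrightarrow\GSp_4(\Ql)\]
with multiplier $\omega\varepsilon^{-3}$. The eigenvalues of $\rho(\Frob_v)$ at a good place $v$ are $q_v^{3/2}$ times the Satake parameters of $\Pi_v$. The Hodge--Tate weights of $\rho$ are $0,1,2,3$ for each embedding. By \cite{Hui}, $\rho$ is irreducible for all but finitely many $\ell$. We write $M=\As(\rho)(3)$, where $\As(\rho)$ is the tensor induction to $\Gamma_\Q$. Thus $M|_{\Gamma_E}=\rho\otimes\rho^\sigma(3)$, and $\Frob_p$ has eigenvalues $\alpha_i\beta_j$ on $M$ for good split $p$.

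At a finite place $v$, the pair $(\Pi_v,\omega_v)$ defines an $L$-packet of tempered representations of $\GSp_4(E_v)$ \cite{GT}. It has one generic member and at most one other member. The latter is a theta lift from the anisotropic quadratic space of dimension four, and it does not exist if $\Pi_v$ is unramified. At a real place the packet is $\{\pi^g,\pi^h\}$.

By \cite[Theorem 7.4.1]{GeT}, every tensor product $\pi$ of members of these local packets occurs in the discrete spectrum with multiplicity one, and no other discrete representation is nearly equivalent to them. They are cuspidal because $\pi_\infty$ is tempered. The everywhere generic member is globally generic, and its theta lift to $\GSO_{3,3}(\A_E)$ is $\Pi\boxtimes\omega$ \cite[Theorem 12.1]{GT}.

\subsection{Hodge numbers and the congruence relation}
\begin{proposition}\label{coh}
Let $\pi_f$ belong to the packet of $(\Pi,\omega)$.
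\begin{enumerate}[(i)]
\item $U(\pi_f)\otimes\pi_f^K$ is the image of an idempotent Hecke operator on $H^6(X_{K,\overline\Q},\Ql(3))$. It is represented by cusp forms, and the corresponding part of $H^6_c$ maps isomorphically onto it.
\item The Hodge--Tate weights of $U(\pi_f)$ are $-3,-2,\dots,3$, with multiplicities $1,2,3,4,3,2,1$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \cite{Fr,FS}, the cohomology of $X_K$ is the direct sum of its cuspidal part and of summands supported on proper parabolic subgroups. A Hecke eigensystem in one of the latter transfers to a noncuspidal isobaric representation of $\GL_4(\A_E)$. By the Jacquet--Shalika theorem it is not the eigensystem of $\Pi$. So the generalized eigenspace of $\Pi$ is cuspidal, and in particular it is a semisimple Hecke module. Cuspidal classes come from $H^6_c$ \cite{Bo}. Poincar\'e duality and the same argument for $\Pi^\vee$ show that the eigenspaces in $H_c^6$ and $H^6$ have the same dimension. This proves (i).

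The $(\mathfrak{gsp}_4,K_0)$-cohomology of $\pi^h$ has Hodge types $(3,0),(0,3)$, and that of $\pi^g$ has types $(2,1),(1,2)$, each with multiplicity one. All four choices of $\pi_\infty$ occur exactly once with $\pi_f$. Hence the Hodge polynomial of the multiplicity space is $(x^3+x^2y+xy^2+y^3)^2$. Now (ii) follows from the de Rham comparison theorem for smooth varieties (see \cite{Ki}), which is compatible with Hecke correspondences.
\end{proof}

\begin{proposition}\label{ES}
Let $k\supset E$ be a Galois number field such that $\omega|_{\Gamma_k}=1$. For almost all primes $p$ which split completely in $k$, every eigenvalue of $\Frob_p$ on $U(\pi_f)$ is one of the $\alpha_i\beta_j$. Consequently every eigenvalue of an element $g\in\Gamma_k$ on $U(\pi_f)$ is an eigenvalue of $g$ on $M$.
\end{proposition}
\begin{proof}
Fix $K$ with $\pi_f^K\neq0$, and let $p=ww'$ be an odd prime, different from $\ell$, at which $K$ is hyperspecial. By \cite[Theorem 1.0.4 and \S2]{Lee}, on the intersection cohomology of the minimal compactification we have $\Frob_p=\Phi_w\Phi_{w'}$. Here $\Phi_w$ and $\Phi_{w'}$ commute with each other and with the Hecke operators, and each is annihilated by its degree four Hecke polynomial. The map $H^6_c\to H^6$ factors through intersection cohomology. So by Proposition \ref{coh}(i), the eigenvalues on $U(\pi_f)$ are among the $\alpha_i\beta_j$, or among their inverses, according to the normalization of the Hecke action. These two sets coincide, because $\Pi^\vee\cong\Pi\otimes\omega^{-1}$ and $\omega_w=\omega_{w'}=1$. The last assertion is a closed condition on $g$, and follows from the Chebotarev theorem.
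\end{proof}

\section{The $\GSp_4(\A)$-distinguished representations}\label{s:period}
\subsection{Notation}
\begin{itemize}
\item $[\mathcal G]=\mathcal G(\Q)\backslash\mathcal G(\A)$ for a group $\mathcal G$ over $\Q$.
\item $(W,\langle\,,\rangle)$ is the four-dimensional symplectic space over $\Q$, so $H=\GSp(W)$.
\item $G^1=\mathrm{Res}_{E/\Q}\Sp(W_E)$, and $G^\natural\subset G$ is the subgroup on which $\lambda$ takes values in $\mathbb G_m$.
\item $\delta\in E^\times$ satisfies $\delta^\sigma=-\delta$, and $\WW$ is $W_E$ regarded as a $\Q$-space with the form $\frac12\mathrm{tr}(\delta^{-1}\langle\,,\rangle)$. Thus $G^\natural\subset\GSp(\WW)$.
\item $\psi$ is a nontrivial character of $\A/\Q$, and $\psi_E(x)=\psi(\frac12\mathrm{tr}(\delta^{-1}x))$.
\item $d(c)=\mathrm{diag}(1,1,c,c)\in G$. The Siegel parabolic subgroup of $G$ fixes a Lagrangian of $\WW$, whose stabilizer in $\GSp(\WW)$ is denoted by $P$.
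\item $\pi=\pi_f\otimes\pi_0\otimes\pi_0$ and $\mu$ are as in Theorem \ref{period}.
\item $D$ is the quaternion algebra over $\Q$ ramified exactly at the places above which $\pi$ is nongeneric. It exists by the choice of $\pi_0$. All these places split in $E$.
\item $V=D\oplus\mathbb H$, where $D$ carries its norm form and $\mathbb H$ is a hyperbolic plane. Then
\[\GSO(V)\cong(\GL_2(D)\times\GL_1)/\{(z,z^{-2})\},\qquad\lambda(g,t)=\mathrm{Nrd}(g)t^2.\]
\end{itemize}

\subsection{The theta lift}
The symplectic spaces $\WW\otimes_\Q V$ and $\mathrm{Res}_{E/\Q}(W_E\otimes_EV_E)$ coincide. So we have a see-saw pair
\[\xymatrix{\Sp(\WW)\ar@{-}[d]\ar@{-}[dr]&\Oo(V_E)\ar@{-}[d]\ar@{-}[dl]\\ \Sp(W_E)&\Oo(V).}\]
Both dual pairs act by the Weil representation $\Omega$ on $\mathcal S(V(\A)^4)=\mathcal S(V(\A_E)^2)$, with respect to $\psi$ and $\psi_E$. We extend $\Omega$ to pairs of similitudes $(g,h)$ with $\lambda(g)=\lambda(h)$, as in \cite{HK}. For $c=\lambda(h)\in\A^\times$, the element $(d(c),h)$ acts by $\varphi\mapsto|c|^{-6}\varphi\circ h^{-1}$ in both dual pairs, so the two extensions agree. Let $\theta(g,h;\varphi)$ be the theta kernel. For $f\in\pi$ and $h\in\GO(V)(\A_E)$, set
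\[\theta(\varphi,f)(h)=\int_{[G^1]}\theta(g_1g,h;\varphi)f(g_1g)\,dg_1,\qquad\lambda(g)=\lambda(h).\]
We take all data finite under the maximal compact subgroups. This does not affect nonvanishing, by continuity.

\begin{proposition}\label{lift}
The theta lift of $\pi$ to $\Oo(D\otimes E)$ vanishes. The functions $\theta(\varphi,f)$ are cuspidal, and their restrictions to $\GSO(V)(\A_E)$ span $\Pi^D\boxtimes\omega$, where $\Pi^D$ has Jacquet--Langlands transfer $\Pi$.
\end{proposition}
\begin{proof}
Consider the first nonzero lift in the Witt tower of $V_E$. It cannot occur in dimension at most two, because $\pi$ is tempered. If it occurred in dimension four, the unramified theta correspondence would show that $\Pi$ is an isobaric sum of two representations of $\GL_2(\A_E)$. This gives the first assertion, and the tower property gives cuspidality.

For nonvanishing we use \cite[Theorem 1.3(ii)]{GQT}, in the case $n=4$, $m=6$. It says that a cuspidal representation $\pi^1$ of $\Sp_4(\A_E)$ whose earlier lifts vanish has a nonzero lift to $\Oo(V_E)$, provided that all local lifts are nonzero and its standard $L$-function is finite and nonzero at $s=1$. Let $\pi^1$ be an irreducible summand of the space of restrictions of forms in $\pi$. Then
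\[L^S(s,\pi^1,\mathrm{Std})=L^S(s,\Pi,\wedge^2\otimes\omega^{-1})/\zeta_E^S(s)\]
is finite and nonzero at $s=1$, since the numerator has a simple pole. The remaining local factors are finite and nonzero there by temperedness \cite{Ya}.

If $\pi_v$ is generic, then $V_v$ is split and $\pi_v$ has a nonzero lift, since the globally generic member has one. If $v$ is finite and $\pi_v$ is nongeneric, then $\pi_v$ lifts to the division algebra $D_v$, and hence to $V_v$. In both cases $\lambda$ is surjective on $\GO(V_v)$, so every constituent of $\pi_v|_{\Sp_4}$ has a nonzero lift. If $\pi_v=\pi^h$, then one of its two constituents, the holomorphic or antiholomorphic discrete series of weight three, lifts to the compact group $\Oo(D_v)$ \cite{KV}, and hence to $\Oo(V_v)$. We can obtain this constituent at both real places by conjugating $\pi^1$ by an element of $\GSp_4(E)$. Thus the global lift is nonzero.

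The lift has central character $\omega$. At almost all places its constituents are isomorphic to $\Pi_v\boxtimes\omega_v$, as for the globally generic member. Multiplicity one and strong multiplicity one for inner forms of $\GL_4$ \cite{BR} give the last assertion.
\end{proof}

For $F\in\Pi^D\boxtimes\omega$, set
\[\mathcal Q_\mu(F)=\int_{\A^\times\GSO(V)(\Q)\backslash\GSO(V)(\A)}F(h)\,\mu^{-1}(\lambda(h))\,dh.\]

\begin{lemma}\label{flicker}
The functional $\mathcal Q_\mu$ is nonzero.
\end{lemma}
\begin{proof}
Extend $\mu$ to a unitary Hecke character $\tilde\mu$ of $E$. Then $\mathcal Q_\mu$ is the $\GL_2(D)$-period on $\Pi^D\otimes\tilde\mu^{-1}$, and the Asai $L$-function of $\Pi\otimes\tilde\mu^{-1}$ has a pole at $s=1$. When $D$ is split, Flicker \cite{Fl} proved that this pole is equivalent to the nonvanishing of the period.

In general we use the local-global principle of Matringe--Offen--Yang \cite[Theorem 1.2 and \S1.4]{MOY}, which holds for all inner forms, including the split one. It states that a cuspidal representation with cuspidal Jacquet--Langlands transfer has a nonzero Galois period if and only if the Asai $L$-function has a pole at $s=1$ and a local condition, called compatibility, holds at each place not split in $E$. By the split case, these local conditions hold for $\Pi\otimes\tilde\mu^{-1}$. Since $D$ is split at all those places, they hold for $\Pi^D\otimes\tilde\mu^{-1}$.
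\end{proof}

\subsection{The see-saw identity}
Let $\Phi_s$ be the standard section of $\Ind_{P(\A)}^{\GSp(\WW)(\A)}\delta_P^{s/5}$ (normalized induction) determined by
\[\Phi_{1/2}(g)=\Omega(g)\varphi(0)\qquad\text{for }g\in\Sp(\WW)(\A).\]
Let $A(g,s,\varphi)$ be its Eisenstein series, and let $A_i(\varphi)$ be the Laurent coefficients at $s=1/2$ of its restriction to $\Sp(\WW)(\A)$.

We recall the regularized theta integral of Kudla--Rallis \cite{KR}. Let $\mathcal E(h,s)$ be the spherical Eisenstein series of $\Oo(V)$ attached to a maximal isotropic subspace. At its rightmost pole $s_V$, which is simple, the residue is a nonzero constant. There is a self-adjoint element $z$ in the centre of the enveloping algebra of $\Oo(V)$ such that $\theta(g,h;\Omega(z)\varphi)$ is rapidly decreasing on $[\Oo(V)]$, and $z$ acts on $\mathcal E(\cdot,s)$ by a nonzero polynomial $p(s)$. Up to a nonzero constant,
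\[B(g,s,\varphi)=p(s)^{-1}\int_{[\Oo(V)]}\theta(g,h;\Omega(z)\varphi)\,\mathcal E(h,s)\,dh.\]
It has a pole of order at most two at $s_V$, with Laurent coefficients $B_i(\varphi)$. When $D$ is split, let $B_i'$ be the analogous coefficients for the four-dimensional space $D$.

\begin{theorem}[{\cite[Theorem 1.1]{GQT}} with $n=4$, $m=6$]\label{SW}
For every $\varphi$ we have $A_{-1}(\varphi)=B_{-2}(\varphi)$ and
\[A_0(\varphi)=B_{-1}(\varphi)-\kappa B_0'(\varphi')+A_{-1}(\varphi'')\]
for a constant $\kappa$ and suitable Schwartz functions $\varphi'$ and $\varphi''$. The term $B'_0(\varphi')$ is omitted if $D$ is a division algebra.
\end{theorem}

For $f\in\pi$ and an automorphic form $F$ on $\Sp(\WW)(\A)$, write $(f,F)=\int_{[G^1]}f(g)F(g)\,dg$.

\begin{lemma}\label{seesaw}
There is a constant $C\neq0$ such that, for all $\varphi$ and all $f\in\pi$,
\[(f,A_{-1}(\varphi))=0\qquad\text{and}\qquad(f,A_0(\varphi))=C\int_{[\SO(V)]}\theta(\varphi,f)(h)\,dh.\]
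\end{lemma}
\begin{proof}
The function $f$ is rapidly decreasing in $g$. The kernel $\theta(g,h;\Omega(z)\varphi)$ is rapidly decreasing in $h$, with bounds of moderate growth in $g$. So we may interchange the two integrals in $(f,B(\cdot,s,\varphi))$. Since $\theta(\varphi,f)$ is a cusp form, it is rapidly decreasing on $[\Oo(V)]$ together with its derivatives, and we may move $z$ onto $\mathcal E$. Up to a nonzero constant we get
\[(f,B(\cdot,s,\varphi))=\int_{[\Oo(V)]}\theta(\varphi,f)(h)\,\mathcal E(h,s)\,dh.\]
The right side has at most a simple pole at $s_V$. Hence $(f,B_{-2}(\varphi))=0$, and $(f,B_{-1}(\varphi))$ is a fixed nonzero multiple of $\int_{[\Oo(V)]}\theta(\varphi,f)$. The same computation for the space $D$, with the first assertion of Proposition \ref{lift}, gives $(f,B_0'(\varphi'))=0$. Theorem \ref{SW} now proves the lemma with $\Oo(V)$ in place of $\SO(V)$.

The functional $\varphi\mapsto\int_{[\SO(V)]}\theta(\varphi,f)$ is $\SO(V)(\A)$-invariant. At any place, the character $\det$ of $\Oo(V)$ occurs in the theta correspondence with $\Sp_{2n}$ only if $n\geq\dim V=6$ (see \cite{SZ}). Here $n=4$. So the functional is $\Oo(V)(\A)$-invariant, and the integrals over $[\Oo(V)]$ and $[\SO(V)]$ are proportional.
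\end{proof}

Now consider the zeta integral
\[Z(s,\varphi,f)=\int_{\A^\times G^\natural(\Q)\backslash G^\natural(\A)}f(g)\,\mu^{-1}(\lambda(g))\,A(g,s,\varphi)\,dg.\]

\begin{proposition}\label{value}
The function $Z(s,\varphi,f)$ is regular at $s=1/2$, and its value there is a fixed nonzero multiple of $\mathcal Q_\mu(\theta(\varphi,f))$.
\end{proposition}
\begin{proof}
For $c\in\Zh^\times$ choose $h_c\in\GSO(V)(\A_f)$ with $\lambda(h_c)=c$. Set $\varphi_c=\Omega(d(c),h_c)\varphi$ and $f_c=\pi(d(c))f$. For $h\in\SO(V)(\A)$ and $g\in\Sp(\WW)(\A)$ we have
\[\theta(\varphi,f)(hh_c)=\theta(\varphi_c,f_c)(h),\qquad A(g\,d(c),s,\varphi)=A(g,s,\varphi_c).\]
The second identity holds because $d(c)$ lies both in $P(\A)$ and in the maximal compact subgroup, so that translation by $d(c)$ preserves standard sections.

For both $\mathcal G=G^\natural$ and $\mathcal G=\GSO(V)$ we have $\lambda(\mathcal G(\A))=\lambda(\mathcal G(\Q))\times\R_{>0}\times\Zh^\times$, and $\R_{>0}$ is covered by the centre. So, up to positive constants,
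\begin{align*}
Z(s,\varphi,f)&=\int_{\Zh^\times}\mu^{-1}(c)\,\big(f_c,A(\cdot,s,\varphi_c)\big)\,dc,\\
\mathcal Q_\mu(\theta(\varphi,f))&=\int_{\Zh^\times}\mu^{-1}(c)\int_{[\SO(V)]}\theta(\varphi_c,f_c)(h)\,dh\,dc.
\end{align*}
The integrands are locally constant in $c$, and we apply Lemma \ref{seesaw} to each of them.
\end{proof}

\subsection{Double cosets}
The set $P(\Q)\backslash\GSp(\WW)(\Q)$ parametrizes the Lagrangians of $\WW$. The subspace $W$ is one of them. The following is the rational form of the orbit decomposition in \cite[\S4.3]{Lu2}.

\begin{lemma}\label{orbits}
Let $\mathcal L\subset\WW$ be a Lagrangian. Either $\mathcal L\in G^1(\Q)W$, or the stabilizer of $\mathcal L$ in $G^\natural$ contains, as a normal subgroup, the unipotent radical of a proper parabolic subgroup of $G$. The stabilizer of $W$ is $H$.
\end{lemma}
\begin{proof}
The form $\langle\,,\rangle$ takes rational values on $\mathcal L$. So for $x\in\mathcal L$ we have $\delta x\in\mathcal L$ if and only if $\langle x,\mathcal L\rangle=0$. Thus $\mathcal L_0=\mathcal L\cap\delta\mathcal L$ is an isotropic $E$-subspace, and $\mathcal L_0\subset\mathcal L\subset\mathcal L_0^\perp$.

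If $\mathcal L_0=0$, then $\langle\,,\rangle$ is nondegenerate on $\mathcal L$. A symplectic basis of $\mathcal L$ is then a symplectic basis of $W_E$, and so $\mathcal L\in G^1(\Q)W$.

If $\mathcal L_0\neq0$, the unipotent radical of the stabilizer of $\mathcal L_0$ acts trivially on $\mathcal L_0^\perp/\mathcal L_0$ and therefore preserves $\mathcal L$. It is normal in the stabilizer of $\mathcal L$, since the latter preserves $\mathcal L_0$. The last assertion is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{period}]
For $\mathrm{Re}(s)\gg0$ we unfold $Z(s,\varphi,f)$ along the $G^\natural(\Q)$-orbits of Lagrangians. For an orbit other than that of $W$, the translated section is left invariant under the unipotent group in Lemma \ref{orbits}. Such an orbit contributes zero, because $f$ is cuspidal.

Let $\gamma\in\Sp(\WW)(\Q)$ carry $W$ to the Lagrangian fixed by $P$. For $h\in H(\A)$ we have
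\[\delta_P(\gamma h\gamma^{-1})=|\det(h|_W)|^5\,|\lambda(h)|^{-10}=1.\]
Therefore
\[Z(s,\varphi,f)=\int_{H(\A)\backslash G^\natural(\A)}\Phi_s(\gamma g)\,\mu^{-1}(\lambda(g))\,\mathcal P_\mu(\pi(g)f)\,dg.\]
If $\mathcal P_\mu$ vanished on $\pi$, then $Z(s,\varphi,f)$ would vanish identically in $s$ for all $\varphi$ and $f$. By Propositions \ref{value} and \ref{lift}, $\mathcal Q_\mu$ would vanish on $\Pi^D\boxtimes\omega$. This contradicts Lemma \ref{flicker}.
\end{proof}

\section{The Tate classes}\label{s:tate}
\subsection{Notation}
\begin{itemize}
\item $(\Pi,\omega)$ is a stable parameter such that $\Pi$ has no self-twist.
\item $\pi_f$ is any member of its packet, and $U=U(\pi_f)$.
\item $\ell_0$ is an auxiliary prime at which the representation $\rho_0$ attached to $\Pi$ is irreducible, and $M_0=\As(\rho_0)(3)$.
\end{itemize}
We will consider the condition
\begin{equation}\label{star}
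\Pi^\sigma\cong\Pi^\vee\otimes\chi\quad\text{for some Hecke character $\chi$ of $E$ of finite order.}
\end{equation}

\subsection{Monodromy groups}
\begin{lemma}\label{strong}
If $\rho$ is irreducible, then it is irreducible on every open subgroup. The derived group $\mathcal S$ of the identity component of its Zariski closure is $\Sp_4$ or $\mathrm{Sym}^3\mathrm{SL}_2$.
\end{lemma}
\begin{proof}
The restriction of $\rho$ to an open normal subgroup is semisimple. It is multiplicity-free because the Hodge--Tate weights are distinct, and $\Gamma_E$ permutes its constituents transitively. Suppose that it is reducible. Then it is a sum of two planes or of four lines. In the second case each line pairs nontrivially with exactly one other line, and we again get two planes which are permuted transitively. So $\rho$ is induced from a quadratic extension, and strong multiplicity one gives a self-twist of $\Pi$. This is excluded. Finally, the two groups named are the only connected semisimple subgroups of $\Sp_4$ which act irreducibly.
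\end{proof}

\begin{proposition}\label{necessary}
If $U^{\Gamma_k}\neq0$ for some prime $\ell$ and some number field $k$, then \eqref{star} holds.
\end{proposition}
\begin{proof}
Enlarge $k$ so that it is as in Proposition \ref{ES} and the Zariski closure $\mathcal G$ of $(\rho_0,\rho_0^\sigma)(\Gamma_k)$ is connected. For almost all $p$ which split completely in $k$, some $\alpha_i\beta_j$ equals $1$. This statement does not involve $\ell$. So every element of $\Gamma_k$ has the eigenvalue $1$ on $M_0$, and the same is true of every element of $\mathcal G$. Hence a maximal torus of $\mathcal G^{\mathrm{der}}$ has the weight zero on $\rho_0\otimes\rho_0^\sigma$.

The group $\mathcal G^{\mathrm{der}}\subset\mathcal S\times\mathcal S$ projects onto both factors. It is not the whole product, since the four-dimensional representation of $\mathcal S$ has no zero weight. By Goursat's lemma its Lie algebra is the graph of an automorphism of the simple Lie algebra of $\mathcal S$, and every such automorphism is inner. Thus $\Hom_{\mathcal G^{\mathrm{der}}}(\rho_0,\rho_0^\sigma)$ is a line. This line is stable under $\Gamma_E$, so $\rho_0^\sigma\cong\rho_0\otimes\chi'$ for a character $\chi'$. Taking determinants shows that $\chi'$ has finite order. Strong multiplicity one gives \eqref{star} with $\chi=\chi'\omega$.
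\end{proof}

\subsection{The Asai $L$-function}
For a Dirichlet character $\mu$ we have the factorization
\begin{equation}\label{factor}
L^S\big(s,\Pi\times\Pi^\sigma\otimes(\mu\circ N)^{-1}\big)=L^S(s,\Pi,\As\otimes\mu^{-1})\,L^S(s,\Pi,\As\otimes\mu^{-1}\eta).
\end{equation}
Neither factor on the right vanishes at $s=1$ \cite{Sh}. The left side has at most a simple pole there, and it has one exactly when $\Pi^\sigma\cong\Pi^\vee\otimes(\mu\circ N)$.

\begin{lemma}\label{asai}
Condition \eqref{star} holds if and only if $L^S(s,\Pi,\As\otimes\mu^{-1})$ has a pole at $s=1$ for some Dirichlet character $\mu$. Such a $\mu$ is unique, the pole is simple, $\chi=\mu\circ N$, and $\mu^2=\omega|_{\A^\times}$.
\end{lemma}
\begin{proof}
By \eqref{factor}, a pole for $\mu$ implies \eqref{star} with $\chi=\mu\circ N$. Conversely, assume \eqref{star}. The character $\chi$ is unique because $\Pi$ has no self-twist.

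We have $M_0|_{\Gamma_E}\cong\End(\rho_0)\otimes\chi$. By Lemma \ref{strong}, the invariants in $M_0$ of a small open normal subgroup $\Gamma'\subset\Gamma_\Q$ form a line. The group $\Gamma_\Q$ acts on this line by a character $\mu_0$ of finite order, with $\mu_0\circ N=\chi$.

The tensor square of the symplectic form on $\rho_0$ is a nondegenerate symmetric form on $M_0$. Its multiplier is the composite of $\omega$ with the transfer map, that is, $\omega|_{\A^\times}$. For small $\Gamma'$ this form is $\Gamma'$-invariant. As $M_0|_{\Gamma'}$ is semisimple, the form is nondegenerate on the line of invariants. Hence $\mu_0^2=\omega|_{\A^\times}$.

By \eqref{factor}, exactly one of $\mu_0$ and $\mu_0\eta$ gives a pole, this pole is simple, and no other character gives one. These two characters have the same square.
\end{proof}

\begin{lemma}\label{irr}
If \eqref{star} holds, then $\rho$ is irreducible for every $\ell\geq5$.
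\end{lemma}
\begin{proof}
By Lemma \ref{asai}, the character $\chi\omega^{-1}$ is trivial on $\A^\times$. So it equals $\xi/\xi^\sigma$ for a unitary Hecke character $\xi$ of $E$. After a twist by $|\cdot|^{it}$ we may assume that $\xi$ has finite order. Since $\Pi^\sigma\cong\Pi\otimes\chi\omega^{-1}$, the representation $\Pi\otimes\xi$ is $\sigma$-invariant. By \cite{AC} it is the base change of a cuspidal representation $\Pi_1$ of $\GL_4(\A)$ with $\Pi_1\not\cong\Pi_1\otimes\eta$.

The identity $\omega\omega^\sigma=\chi^2$ shows that $\omega\xi^2$ is $\sigma$-invariant, so $\omega\xi^2=\omega_1\circ N$. Then
\[L^S(s,\Pi,\wedge^2\otimes\omega^{-1})=L^S(s,\Pi_1,\wedge^2\otimes\omega_1^{-1})\,L^S(s,\Pi_1,\wedge^2\otimes\omega_1^{-1}\eta),\]
and one factor on the right has a pole at $s=1$. By \cite{GeT}, $\Pi_1$ is the transfer of a cuspidal representation of $\GSp_4(\A)$ with archimedean component $\pi^h$. Weiss \cite[Theorem 1.1]{We} proved that the Galois representation $r$ of such a representation, whose transfer is cuspidal, is irreducible for all $\ell\geq5$. (His de Rham hypothesis is automatic in cohomological weight.) As $r\not\cong r\otimes\eta$, the restriction $r|_{\Gamma_E}\cong\rho\otimes\xi$ is irreducible.
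\end{proof}

\subsection{The upper bound}
\begin{proposition}\label{upper}
Assume \eqref{star} and $\ell\geq5$. Then $\dim U^{\Gamma_k}\leq1$ for every number field $k$.
\end{proposition}
\begin{proof}
We may enlarge $k$ and replace $U$ by its semisimplification, since neither step decreases the dimension of the invariants. Choose $k$ as in Proposition \ref{ES}, with $\chi|_{\Gamma_k}=1$, and such that the Zariski closure $\mathcal G$ of $\Gamma_k$ in $\GL(U)\times\GL(\rho)$ is connected. Then $\mathcal G$ is reductive and $M|_{\Gamma_k}\cong\End(\rho)$. Write
\[\mathrm{Lie}\,\mathcal G=\mathfrak s\oplus\mathfrak n,\]
where $\mathfrak n$ is the kernel of the action on $\End(\rho)$ and $\mathfrak s$ is the complementary ideal. By Lemmas \ref{irr} and \ref{strong}, $\mathfrak s$ acts on $\rho$ as $\mathfrak{sp}_4$ or as $\mathrm{Sym}^3\mathfrak{sl}_2$, while $\mathfrak n$ acts by scalars.

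By Proposition \ref{ES} and Zariski density, every eigenvalue of an element of $\mathcal G$ on $U$ is one of its eigenvalues on $\End(\rho)$. A maximal torus of $\mathcal G$ is an irreducible variety, so each of its weights on $U$ is one of its weights on $\End(\rho)$. Therefore a Cartan subalgebra of $\mathfrak n$ acts trivially on $U$. As $\mathfrak n$ is reductive, all of $\mathfrak n$ acts trivially on $U$.

Fix a place of $k$ above $\ell$ and an embedding of its completion in $\Ql$. The corresponding Sen operator is a semisimple element of $\mathrm{Lie}\,\mathcal G\otimes\C_\ell$, whose eigenvalues on each representation are the Hodge--Tate weights. Let $\Theta$ be its component in $\mathfrak s\otimes\C_\ell$. It has trace zero on $\rho$, so $2\Theta$ has eigenvalues $-3,-1,1,3$ there. For either possibility for $\mathfrak s$, it follows that $2\Theta$ is the neutral element of a principal $\mathfrak{sl}_2$ in $\mathfrak s\otimes\C_\ell$.

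On $U$, the element $\Theta$ acts as the Sen operator. By Proposition \ref{coh}(ii), the eigenvalues $0$ and $2$ of $2\Theta$ have multiplicities $4$ and $3$. The invariants of this $\mathfrak{sl}_2$ thus have dimension $4-3=1$, and they contain the invariants of $\Gamma_k$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}
\subsection{The classes of the Siegel cycles}
For $K'\subset K\cap H(\A_f)$, let $Y_{K'}$ be the Siegel threefold of level $K'$, and let $j:Y_{K'}\to X_K$ be the natural finite morphism. The similitude character identifies the set of geometric components of $Y_{K'}$ with $\Q^\times\backslash\A^\times/\R_{>0}\lambda(K')$, and $\Gamma_\Q$ acts on this set through class field theory. For a Dirichlet character $\mu$ which is trivial on $\lambda(K')$, set
\[Z_\mu=\sum_{C}\mu^{-1}(C)\,j_*[C]\in H^6(X_{K,\overline\Q},\Ql(3)),\]
where $C$ runs over the components. The group $\Gamma_\Q$ acts on $Z_\mu$ by $\mu^{\pm1}$. The sign depends only on conventions and will not matter.

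Let $\pi=\pi_f\otimes\pi_\infty$ belong to a stable packet. An element $\varpi\in\Hom_{K_0\times K_0}(\wedge^6(\mathfrak p\oplus\mathfrak p),\pi^K)$ defines a closed, rapidly decreasing form on $X_K(\C)$. By \cite{Bo} it has a class in $H^6_c$, whose pairing with a closed subvariety is given by integration. Let $\mathbf e$ generate $\wedge^6\mathfrak p$, where $\mathfrak p$ is embedded diagonally in $\mathfrak p\oplus\mathfrak p$. Then
\begin{equation}\label{pairing}
\langle\varpi,Z_\mu\rangle=\int_{Y_{K'}(\C)}\mu^{-1}(\lambda)\,j^*\varpi=c\cdot\mathcal P_\mu(\varpi(\mathbf e)),\qquad c\neq0,
\end{equation}
if $\mu^2=\omega|_{\A^\times}$. For other $\mu$ the pairing vanishes, as one sees by integrating over the centre.

\begin{proposition}\label{nonzero}
Let $\pi_0$ be $\pi^g$ or $\pi^h$. If $\mathcal P_\mu$ is nonzero on $\pi_f\otimes\pi_0\otimes\pi_0$, then $Z_\mu$ has a nonzero $\pi_f^\vee$-component for suitable $K$ and $K'$.
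\end{proposition}
\begin{proof}
The real place of $\Q$ splits in $E$. By Schur's lemma, the space of $\mu_\infty\circ\lambda$-equivariant functionals on $\pi_0\otimes\pi_0$ is spanned by a nondegenerate pairing $b$. Hence $\mathcal P_\mu=\mathcal P_f\otimes b$, where $\mathcal P_f$ is a nonzero functional on $\pi_f$. Choose $K$ and $v\in\pi_f^K$ with $\mathcal P_f(v)\neq0$.

The wedge product makes $\wedge^3\mathfrak p$ a self-dual representation of $K_0$. Together with $b$, it defines a perfect pairing
\[\Hom_{K_0}(\wedge^3\mathfrak p,\pi_0)\times\Hom_{K_0}(\wedge^3\mathfrak p,\pi_0)\longrightarrow\Hom(\wedge^6\mathfrak p,\C)\]
of two-dimensional spaces. Choose $\varpi_1$ and $\varpi_2$ with $b(\varpi_1\wedge\varpi_2)\neq0$, and let $\varpi=v\otimes\varpi_1\otimes\varpi_2$. Then
\[\mathcal P_\mu(\varpi(\mathbf e))=\mathcal P_f(v)\cdot b(\varpi_1\wedge\varpi_2)(\mathbf e)\neq0.\]
By \eqref{pairing}, $Z_\mu$ pairs nontrivially with the $\pi_f$-part of $H^6_c$. This part is dual to the $\pi_f^\vee$-part of $H^6$.
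\end{proof}

\begin{proposition}\label{converse}
If some Siegel cycle has a nonzero $\pi_f$-component, then $\pi_f$ is balanced.
\end{proposition}
\begin{proof}
After a Hecke translation, the cycle is a multiple of some $j_*[C]$, and hence a linear combination of classes $Z_\mu$. By Proposition \ref{coh}(i) and \eqref{pairing}, some $\mathcal P_\mu$ is nonzero on a cuspidal representation with finite part $\pi_f^\vee$. So each $\pi_p^\vee$ has a nonzero $(H(\Q_p),\mu_p\circ\lambda)$-equivariant functional.

If $p=ww'$ is split, this says that $\pi_{w'}$ is a twist of $\pi_w^\vee$. So both are generic or neither is.

If there is a single place $v$ above $p$, then a twist of $\pi_v^\vee$ has a nonzero $\GSp_4(\Q_p)$-invariant functional. Lu \cite[Theorem 1.1(i)]{Lu2} proved that a theta lift from $\GO_{4,0}(E_v)$ has no such functional. The family of these lifts is stable under twists and contragredients, so $\pi_v$ is generic by \S\ref{packets}.
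\end{proof}

\subsection{The proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
Part (i) follows from Proposition \ref{necessary} and Lemma \ref{asai}.

Suppose that there is a pole for $\mu$. By Lemma \ref{asai}, $\mu$ is unique, $\mu^2=\omega|_{\A^\times}$, and \eqref{star} holds. Let $T=\bigcup_kU(\pi_f)^{\Gamma_k}$. Proposition \ref{upper} gives $\dim T\leq1$, and Proposition \ref{converse} gives the ``only if'' in (ii).

Assume now that $\pi_f$ is balanced. The hypotheses of Theorem \ref{period} hold for $(\Pi^\vee,\omega^{-1})$, $\pi_f^\vee$ and $\mu^{-1}$. By Proposition \ref{nonzero}, the $\pi_f$-component $z_0$ of some $Z_{\mu^{-1}}$ is nonzero. This completes (ii).

The class $z_0$ lies in $T\otimes\pi_f$, and $\Gamma_\Q$ acts on it by $\mu^{\pm1}$. So $T$ is a line on which $\Gamma_\Q$ acts by $\mu^{\pm1}$. This is the dimension formula in (iii).

Let $\mathcal Z$ be the span of the classes of all Siegel cycles in $\varinjlim_KH^6(X_{K,\overline\Q},\Ql(3))$. It is stable under $G(\A_f)$, so it contains $z_0$ by Proposition \ref{coh}(i). As $T\otimes\pi_f$ is irreducible, $\mathcal Z$ contains $T\otimes\pi_f$. Pushing forward to level $K$, we see that every element of $T\otimes\pi_f^K$ is a linear combination of classes of Siegel cycles on $X_K$. The Galois group permutes the Siegel cycles with finite orbits. If the element is fixed by $\Gamma_k$, averaging over these orbits expresses it in terms of $k$-rational cycles.
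\end{proof}

Formula \eqref{pole} follows from Theorem \ref{main}. Indeed, no factor on its right side vanishes at $s=1$, and only the factor with $\chi=\mu^{-1}$ can have a pole, which is simple.

\begin{proof}[Proof of Corollary \ref{levelone}]
The variety $X_{G(\Zh)}$ is the quotient of a neat $X_K$ by a finite group. So Theorem \ref{main} applies to it, by taking invariants and pushing cycles forward. Let $\pi_f$ be a member of a stable packet with a vector fixed by $G(\Zh)$. Then $\Pi$ is unramified at every finite place. The local packets there are singletons, so $\pi_f$ is generic. A self-twist $\chi$ of $\Pi$ is unramified at every finite place and satisfies $\chi^4=1$. Since the narrow class number is odd, $\chi=1$.
\end{proof}

\subsection{Further discussion}
The restriction $\ell\geq5$ is used only in Lemma \ref{irr}. Theorem \ref{main} also holds for $\ell=2$ or $3$ whenever $\rho$ is irreducible.

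We have not proved the Tate conjecture for all of $H^6(X_K)$. Endoscopic and CAP parameters, and stable parameters with a self-twist, are not treated here. For an unbalanced $\pi_f$ in case (ii) of Theorem \ref{main}, one still expects a line of Tate classes. Proposition \ref{converse} shows that it would have to come from cycles other than the Siegel cycles.

\end{document}
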